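\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\bv}{\mathbf v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Mbar}{\overline M}
\newcommand{\btau}{\overline\tau}
\DeclareMathOperator{\wt}{wt}
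\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DR}{DR}

\title[Completed cycles for surfaces]{Counting curves with multiple points\\ completed cycles for surfaces {\it\&} the KdV hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Gromov--Witten/Hurwitz correspondence for surfaces. On every smooth projective surface, absolute or relative to a smooth divisor, and in every genus, the stationary descendant $\tau_k(pt)$ equals an explicit polynomial in the conditions that a curve have a multiple point at a given position. The polynomial is a Hamiltonian of the KdV hierarchy, and there are no other universal relations among these conditions. Inverting the correspondence gives a blow-up formula in all genera. We deduce that, in a fixed curve class, the stationary invariants of all genera assemble into a rational function with poles among the numbers $-4/j^2$. With Hodge classes inserted, KdV is replaced by the intermediate long wave hierarchy.
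\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
This paper compares three kinds of conditions that may be imposed on a curve at a point of a smooth complex projective surface $S$:
\begin{enumerate}
\item stationary descendants $\tau_k(pt)$;
\item multiple point conditions $e_m$;
\item tangency conditions $p_m$.
\end{enumerate}
We show that each family is given by polynomials in each of the others, and we compute these polynomials. They do not depend on the surface, the curve class or the genus.

{\bf Stationary descendants} couple a point condition with the $k$-th power of a cotangent line class. Their invariants are rational numbers of either sign. In a fixed curve class they are typically nonzero in infinitely many genera, because contracted components contribute.

{\bf Multiple point conditions} ask a curve to pass $m$ times through a given point. To impose $e_m$, one blows up the point and subtracts $m$ times the exceptional curve from the curve class. A product of such conditions is imposed at distinct points (Definition~\ref{def-bracket}). The resulting numbers involve no cotangent lines, and they play the role that Hurwitz numbers play for target curves. For the plane, they include the Severi degrees.

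{\bf Tangency conditions} are obtained by treating the $e_m$ as elementary symmetric functions and passing to the power sums:
\begin{equation}\label{eq-newton}
1+\sum_{m\geq1}e_my^m=\exp\Big(\sum_{m\geq 1}\frac{(-1)^{m-1}}{m}\,p_my^m\Big).
\end{equation}
In Theorem~\ref{thm-tangency} we identify $p_m$ with contact of order $m$, at a fixed point, to any smooth curve of large degree.

The {\bf KdV hierarchy} links the first family to the other two. Its Hamiltonians are the constant terms $H_k(v)$ of certain differential polynomials $v^{k+2}/(k+2)!+\cdots$ in a Laurent series $v(y)$. Our main result, Theorem~\ref{thm-main}, is that
\begin{equation}\label{eq-main}
\tau_k(pt)=H_k\Big(y^{-1}+\sum_{m\geq1}m\,p_m\,y^m\Big)
\end{equation}
inside the Gromov--Witten invariants of every surface. The substitution may be made at any number of points, in the presence of relative conditions along a smooth divisor, and alongside descendants of arbitrary classes of positive degree. We call the right-hand side a \emph{completed cycle}.

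Formula \eqref{eq-main} can be solved for the $e_m$, which gives a blow-up formula in all genera (Corollary~\ref{cor-blowup}). It also controls the dependence on the genus. For every surface and every curve class $\beta$, the series
\[
\sum_{g}\ \sum_{k_1,\ldots,k_n}\big\langle\tau_{k_1}(pt)\cdots\tau_{k_n}(pt)\big\rangle_{g,\beta}\ \prod_{i=1}^n(2k_i+1)!!\,z_i^{k_i}
\]
is a rational function with poles only along $z_i=-4/j^2$, for $j$ a positive integer. It is given explicitly by finitely many multiple point invariants (Theorem~\ref{thm-rational}). Theorem~\ref{thm-hodge} extends \eqref{eq-main} to linear Hodge integrals.

\subsection{Context and Motivation}
For target curves, Okounkov and Pandharipande~\cite{OP} proved that a stationary descendant is a universal combination of ramification conditions, with explicit coefficients. For Hirzebruch surfaces, Cavalieri, Johnson, Markwig and Ranganathan~\cite{CJMR} expressed stationary descendants through tropical curves, floor diagrams and operators on a Fock space, extending \cite{BG,BGM,CP}. Their formulas take the one-point invariants of all genera as input. That work is our starting point. We ask what a stationary descendant counts, on an arbitrary surface, and Section~\ref{sec-operators} returns to their operators.

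The closest earlier results are in genus zero. Gathmann~\cite{Gat} related tangency to double points for rational plane curves, which in our notation is $p_2=e_1^2-2e_2$. McDuff and Siegel~\cite{McS} gave a recursion expressing counts of rational curves with local tangency conditions through invariants of blow-ups. Mikhalkin and Siegel~\cite{MiS} computed the genus zero stationary descendants of ellipsoids. For a thin ellipsoid, their formula gives the coefficients of the terms with $h=0$ in \eqref{eq-explicit} below. In genus at most two, first descendants on the plane were related to characteristic numbers in \cite{GKP}. For toric surfaces, descendants with the top Hodge class inserted were computed tropically in \cite{KSU}, building on \cite{Bou}.

Blow-up formulas in which the multiplicity is $0$ or $1$ go back to Hu~\cite{Hu} and Gathmann~\cite{Gat}. Lee and Parker~\cite{LP} treated surfaces with $p_g>0$, and observed that a universal formula has to account for the very different behavior of rational surfaces. In Corollary~\ref{cor-blowup} that difference is carried by the stationary descendants of $S$. KdV also appears in the blow-up formulas of Donaldson--Witten theory~\cite{EGM}. Theorem~\ref{thm-rational} may be compared with the rationality of descendant series for stable pairs on threefolds~\cite{Pan}.

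The proof has two steps. We first degenerate all the conditions into a projective plane, as in the absolute/relative correspondences of \cite{HLR,MP}. This turns each condition into a vector in the Fock space of a line. We do not compute these vectors. Instead we note that this Fock space has exactly one generator in each weight, as does the algebra of stationary descendants. It follows that an identity holds on all surfaces once it holds for the fiber classes of a ruled surface. In the second step we compute in those classes. The multiple points are handled by a multiple cover formula, in the manner of Gross, Pandharipande and Siebert~\cite{GPS}. The descendants become integrals over double ramification cycles, which Buryak~\cite{Bur} identified with the KdV Hamiltonians.

Three limits of the results should be stated. We do not allow descendants of the identity class, and we take the relative divisor to be smooth. Also, we do not claim that the multiple point invariants always count algebraic curves; see Remark~\ref{rem-enumerative}.

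Section~\ref{sec-setup} defines the invariants, and Section~\ref{sec-completed} introduces completed cycles and states the correspondence. The two steps of the proof occupy Sections~\ref{sec-fock} and~\ref{sec-ruled}. Section~\ref{sec-relative} treats tangency conditions and Hirzebruch surfaces, Section~\ref{sec-rational} proves rationality, and Section~\ref{sec-hodge} adds Hodge classes.

\section{Descendants and multiple points}\label{sec-setup}

\subsection{Local conditions}
We work over the complex numbers, and cohomology has rational coefficients.

\begin{notation}\textit{(Discrete data)}
A \textbf{background} $\sB=(S,\Delta,\beta,\nu,\omega)$ consists of:
\begin{itemize}
\item a smooth connected projective surface $S$ and a class $\beta\in H_2(S,\ZZ)$;
\item a smooth divisor $\Delta\subset S$, possibly empty or disconnected;
\item a list $\nu$ of pairs $(\nu_j,\delta_j)$, each a contact order along $\Delta$ and a class $\delta_j\in H^*(\Delta)$;
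\item a product $\omega=\prod_i\tau_{l_i}(\gamma_i)$ of descendants of classes $\gamma_i\in H^{>0}(S)$.
\end{itemize}
All classes are homogeneous, and contact points are labeled. If $\Delta=\emptyset$ and $\omega=1$, we denote the background by $\beta$.
\end{notation}

The genus of a possibly disconnected curve $C$ is $g=1-\chi(\cO_C)$, so that $g-1$ is additive. The space of relative stable maps with $n$ interior markings and $\ell$ contact points has virtual dimension
\begin{equation}\label{eq-vdim}
-(K_S+\Delta)\cdot\beta+g-1+n+\ell.
\end{equation}

\begin{definition}
A \textbf{local condition} is an element of the polynomial ring
\[
\sL=\QQ[\tau_0,\tau_1,\ldots,e_1,e_2,\ldots],\qquad \wt\tau_k=k+1,\quad \wt e_m=m.
\]
We write $\Lambda=\QQ[e_1,e_2,\ldots]$ and define $p_m\in\Lambda$ by \eqref{eq-newton}. Thus $p_m$ is homogeneous of weight $m$, and the products $p_\mu=\prod_jp_{\mu_j}$, indexed by partitions, form a basis of $\Lambda$.
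\end{definition}

\begin{definition}\label{def-bracket}
Let $A=\tau_{k_1}\cdots\tau_{k_n}e_{m_1}\cdots e_{m_r}$. Let $\pi:\widetilde S\to S$ be the blow-up of $r$ distinct points of $S\smallsetminus\Delta$, with exceptional curves $E_i$, and put $\widetilde\beta=\pi^!\beta-\sum m_iE_i$. The \textbf{bracket} of $A$ is
\[
\langle A\rangle_\sB=\sum_{g\in\ZZ}\big\langle\tau_{k_1}(pt)\cdots\tau_{k_n}(pt)\cdot\pi^*\omega\ \big|\ \nu\big\rangle^{(\widetilde S,\Delta),\bullet}_{g,\widetilde\beta}.
\]
Here the domain of a map $f$ may be disconnected, but we \textbf{exclude} connected components that carry no marked point and are contracted by $\pi\circ f$. We extend the bracket linearly to $\sL$.
\end{definition}

The bracket is a finite sum of products of connected invariants. By deformation invariance, it does not depend on the points that are blown up. For a monomial $A$, only one genus contributes, by \eqref{eq-vdim}. In a fixed background, raising the weight of $A$ by one raises that genus by one.

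\begin{remark}\label{rem-enumerative}
The number $\langle e_{m_1}\cdots e_{m_r}\rangle_\beta$ is built from invariants of $\widetilde S$ with no insertions. By \cite{GW,Sie}, these are finite signed counts of pseudoholomorphic curves, weighted by their automorphisms, for a generic almost complex structure. For $S=\PP^2$, the $\langle e_1^r\rangle_d$ are the Severi degrees of \cite{CH}. The invariants of blow-ups of the plane at a few points also count algebraic curves~\cite{Vak}, and Parker~\cite{Par} gives a tropical formula for any number of points.
\end{remark}

\begin{lemma}\label{lem-constant}
Suppose a connected component is contracted by $\pi\circ f$, has at least one marking, and has only markings of the form $\tau_k(pt)$. Then it contributes zero.
\end{lemma}

\begin{proof}
Represent the point class by a point away from $\Delta$ and the $E_i$. The component must then be constant. In genus $h$, the obstruction bundle over that point is $\mathbb E^\vee\oplus\mathbb E^\vee$, where $\mathbb E$ is the Hodge bundle. Its Euler class $\lambda_h^2$ vanishes for $h>0$ by Mumford's relation. If $h=0$, there are at least three markings, and $pt\cdot pt=0$.
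\end{proof}

\subsection{Degeneration}
Let $Z\subset S\smallsetminus\Delta$ be a point or a smooth connected projective curve, and assume that the classes in $\omega$ restrict to zero on $Z$. The special fiber of the deformation to the normal cone of $Z$ is $S'\cup_DY$, where $S'=\mathrm{Bl}_ZS$ and $Y=\PP(N_Z\oplus\cO)$.

Let $\eta$ be a partition whose parts are weighted by elements of a homogeneous basis of $H^*(D)$ containing $1$ and $pt$. Write $\eta^\vee$ for the same partition with the dual classes, and put
\[
\fz(\eta)=\frac{\prod_j\eta_j}{|\Aut\eta|}.
\]
We use the same symbol for ordinary partitions. For monomials $A'$ and $A''$, Li's degeneration formula~\cite{Li} reads
\begin{equation}\label{eq-deg}
\langle A'A''\rangle_\sB=\sum_{\beta',\beta'',\eta}\fz(\eta)\,
\langle A'\rangle_{(S',\,\Delta+D,\,\beta',\,\nu\cup\eta,\,\omega)}\,
\langle A''\rangle_{(Y,\,D,\,\beta'',\,\eta^\vee,\,1)},
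\end{equation}
where the images of $\beta'$ and $\beta''$ in $S$ add up to $\beta$. Odd classes of $D$ carry the usual signs, but they will never contribute.

To obtain \eqref{eq-deg}, choose disjoint sections of the family, \'etale locally near the special fiber, one for each factor of $A'A''$. Let them pass through general points of $S'$ for the factors of $A'$, and of $Y$ for the factors of $A''$. Blow up the sections belonging to the $e_m$, use the others to extend the point classes, and pull back the classes in $\omega$ from $S$. A curve class on the general fiber is determined by its image in $S$ and its degrees on the new exceptional divisors, so no two curve classes are identified in the total space.

The excluded components agree on the two sides of \eqref{eq-deg}. Indeed, consider a connected curve in the special fiber which is contracted in $S$. After blowing down the added points, each of its pieces in $S'$ has class $jD$ with $j\geq0$ if $Z$ is a point, and class zero if $Z$ is a curve. Since $D^2=-1$ in the first case, such a piece has no contact with $D$. The curve therefore lies on one side and has no contact with $D$. As $D\subset Y$ is ample relative to $Z$, the curve is contracted on that side. The converse is clear.

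\section{Completed cycles}\label{sec-completed}

\subsection{KdV Hamiltonians}
A prime denotes the derivation $y\,d/dy$. The \textbf{Gelfand--Dickey polynomials}~\cite{GD} are the polynomials $R_n$ in $v,v',v'',\ldots$ defined by $R_0=1$ and
\begin{equation}\label{eq-lenard}
(2n+1)R_{n+1}'=2vR_n'+v'R_n-\tfrac14R_n''',\qquad R_{n+1}|_{v=0}=0.
\end{equation}
For instance $R_1=v$ and $R_2=\frac12v^2-\frac1{12}v''$. For a formal Laurent series $v=\sum_{a\neq0}v_ay^a$, put
\[
H_k(v)=[y^0]\,R_{k+2}(v),\qquad k\geq0.
\]
Under $y=e^{ix}$, these are the Hamiltonians of the hierarchy of the KdV equation $v_t=vv_x+\frac1{12}v_{xxx}$.

Let $\DR_h(0,a_1,\ldots,a_n)$ be the double ramification cycle. This is the pushforward to $\Mbar_{h,n+1}$ of the virtual class of rubber maps to $\PP^1$ with orders $a_i$ over $0$ and $\infty$, and it has dimension $2h-2+n$. We use the following result.

\begin{theorem}[Buryak {\cite[Section 4]{Bur}}]\label{thm-buryak}
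The double ramification hierarchy of the trivial cohomological field theory is the KdV hierarchy. That is,
\begin{equation}\label{eq-buryak}
H_k(v)=\sum_{h\geq0}\sum_{n\geq2}\frac{(-1)^h}{n!}\sum_{\substack{a_1+\cdots+a_n=0\\ a_i\neq0}}\Big(\int_{\DR_h(0,a_1,\ldots,a_n)}\lambda_h\psi_1^k\Big)v_{a_1}\cdots v_{a_n}.
\end{equation}
\end{theorem}

\subsection{The correspondence}

\begin{definition}\label{def-completed}
The \textbf{completed cycles} are the symmetric functions
\[
\btau_k=H_k\Big(y^{-1}+\sum_{m\geq1}m\,p_m\,y^m\Big)\in\Lambda.
\]
\end{definition}

In \eqref{eq-buryak}, only lists made of a partition $\mu$ and $|\mu|$ copies of $-1$ now survive. Counting their orderings gives
\begin{equation}\label{eq-explicit}
\btau_k=\sum_{\mu\neq\emptyset}\fz(\mu)\,\rho_{k,\mu}\,p_\mu,\qquad
\rho_{k,\mu}=\frac{(-1)^h}{|\mu|!}\int_{\DR_h(0,\mu,-1,\ldots,-1)}\lambda_h\psi_1^k,
\end{equation}
where $h=k+2-|\mu|-\ell(\mu)$ must be non-negative. Hence $|\mu|\leq k+1$, with equality only for $\mu=(k+1)$ and $h=0$. Since $\int_{\Mbar_{0,k+3}}\psi_1^k=1$, we find
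\begin{equation}\label{eq-triangular}
\btau_k=\frac{p_{k+1}}{k!}+(\text{terms of weight at most }k).
\end{equation}
In particular, the completed cycles generate $\Lambda$ freely.

\begin{example}
The first completed cycles are
\begin{align*}
\btau_0&=p_1,\\
\btau_1&=p_2-\tfrac1{12}p_1,\\
\btau_2&=\tfrac12p_3+\tfrac14p_1^2-\tfrac14p_2+\tfrac1{240}p_1,\\
\btau_3&=\tfrac16p_4+\tfrac13p_1p_2-\tfrac14p_3-\tfrac1{24}p_1^2+\tfrac3{80}p_2-\tfrac1{6720}p_1.
\end{align*}
\end{example}

\begin{theorem}[Correspondence theorem]\label{thm-main}
For every background $\sB$ and all $k_1,\ldots,k_n\geq0$,
\[
\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_\sB=\langle\btau_{k_1}\cdots\btau_{k_n}\rangle_\sB.
\]
More precisely, a local condition has vanishing bracket in all backgrounds if and only if it lies in the ideal of $\sL$ generated by the differences $\tau_k-\btau_k$.
\end{theorem}

The proof is given in Section~\ref{sec-proof}. Together with \eqref{eq-triangular}, the theorem has the following consequence.

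\begin{corollary}[Blow-up formula]\label{cor-blowup}
For each $m\geq1$, let $\overline e_m\in\QQ[\tau_0,\ldots,\tau_{m-1}]$ be the polynomial which expresses $e_m$ in terms of completed cycles. Then, for every background and every $A\in\sL$,
\[
\langle e_{m_1}\cdots e_{m_r}A\rangle_\sB=\langle\overline e_{m_1}\cdots\overline e_{m_r}A\rangle_\sB.
\]
In particular, the stationary invariants of $S$ determine those of its blow-ups in the classes $\pi^!\beta-\sum m_iE_i$.
\end{corollary}

For example, $\overline e_1=\tau_0$, and
\[
\overline e_2=\tfrac12\tau_0^2-\tfrac12\tau_1-\tfrac1{24}\tau_0,\qquad
\overline e_3=\tfrac16\tau_0^3-\tfrac12\tau_0\tau_1+\tfrac23\tau_2-\tfrac5{24}\tau_0^2+\tfrac16\tau_1+\tfrac1{90}\tau_0.
\]

\begin{example}
Let $S=\PP^2$, and write $\btau_1=e_1^2-2e_2-\frac1{12}e_1$. One cubic passes through nine general points, and twelve rational cubics pass through eight. No cubic passes through seven general points and is singular at an eighth. So in genus one
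\[
\langle\tau_1\tau_0^7\rangle_3=1-2\cdot0-\tfrac{12}{12}=0,
\]
in agreement with the genus one topological recursion relation. The Severi degrees $27$ and $225$ for quartics give, in genus two,
\[
\langle\tau_1\tau_0^{11}\rangle_4=27-2\cdot1-\tfrac{225}{12}=\tfrac{25}4.
\]
\end{example}

\section{Local conditions via the Fock space}\label{sec-fock}

Let $\cF$ be the vector space with basis the partitions $\eta$ weighted by the classes $1,pt\in H^*(\PP^1)$. This is the Fock space used in \cite{CJMR,CP}. We grade it by adding up, over the parts of $\eta$, the weights
\[
\wt(j,1)=2j-1,\qquad \wt(j,pt)=2j.
\]
There is exactly one kind of part of each positive weight. The same is true of the generators of $\QQ[\tau]=\QQ[\tau_0,\tau_1,\ldots]$. So the subspaces of weight at most $N$ satisfy
\begin{equation}\label{eq-dim}
\dim\cF_{\leq N}=\dim\QQ[\tau]_{\leq N}<\infty.
\end{equation}

\begin{definition}
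Let $L\subset\PP^2$ be a line. The \textbf{vector} of a local condition $A$ is
\[
\bv(A)=\sum_\eta\fz(\eta)\,\langle A\rangle_{(\PP^2,\,L,\,|\eta|L,\,\eta^\vee,\,1)}\cdot\eta.
\]
\end{definition}

\begin{proposition}\label{prop-vector}
The vector has the following properties.
\begin{enumerate}[(A)]
\item If $A$ has weight at most $N$, then $\bv(A)\in\cF_{\leq N}$.
\item For every background $\sB$ there is a linear form $f_\sB$ on $\cF$ such that $\langle A\rangle_\sB=f_\sB(\bv(A))$ for all $A\in\sL$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A=\tau_{k_1}\cdots\tau_{k_n}e_{m_1}\cdots e_{m_r}$. Suppose that $\eta$ occurs in $\bv(A)$, that it has size $d$ and $\ell$ parts, and that $s$ of its parts carry the class $1$. Then $\eta^\vee$ has $s$ point classes, and \eqref{eq-vdim} requires
\[
2d-\sum m_i+g-1+n+\ell=\sum(k_j+2)+s.
\]
Since $\wt\eta=2d-s$, this says that $\wt\eta=\wt A-(g-1+\ell)$.

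A connected component with no contact point has degree zero in $\PP^2$. It is either excluded or contributes zero by Lemma~\ref{lem-constant}. So in a nonzero term, each component $c$ has $\ell_c\geq1$ contact points, and
\[
g-1+\ell=\sum_c(g_c-1+\ell_c)\geq0.
\]
This proves (A).

For (B), apply \eqref{eq-deg} with $Z$ a point, $A'=1$ and $A''=A$. The classes in $\omega$ restrict to zero on $Z$ because they have positive degree. We have $(Y,D)=(\PP^2,L)$, and the two curve classes are determined by $|\eta|$. The factor coming from $S'$ does not depend on $A$, and we take it as $f_\sB(\eta)$.
\end{proof}

\section{Local conditions via ruled surfaces}\label{sec-ruled}

\subsection{Fiber classes}
Let $Y\to C$ be a $\PP^1$-bundle over a smooth connected projective curve, with fiber $F$ and a section $B$. Let $\widetilde Y$ be the blow-up of $Y$ at finitely many points which lie off $B$ and in distinct fibers.

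\begin{lemma}\label{lem-fibers}
Consider a connected genus $h$ invariant of $(\widetilde Y,B)$ which is not of the excluded type. Assume that its class has degree zero over $C$, and that its interior insertions are stationary descendants. Let $\mu$ be its list of contact orders, with size $d$ and length $\ell$, and take the boundary classes from a basis as in \eqref{eq-deg}. The invariant vanishes except in the following cases.
\begin{enumerate}[(a)]
\item There is no interior marking, the class is $F$, $h=0$, and the boundary class is $pt$. The value is $1$.
\item There is no interior marking, the class is $d(F-E_i)$, $h=0$, $\mu=(d)$, and the boundary class is $1$. The value is $(-1)^{d-1}/d^2$.
\item There is one interior insertion $\tau_k(pt)$, the class is $dF$ with $d\geq1$, $h=k+2-d-\ell$, and all boundary classes are $1$. The value is $\rho_{k,\mu}$.
\end{enumerate}
\end{lemma}

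\begin{proof}
A connected curve of degree zero over $C$ lies in one fiber. So the moduli space maps to $C$, and all boundary classes are pulled back along this map.

Suppose first that there is no interior marking. Then $d\geq1$, since the component is not excluded. If the class is $dF$, the virtual dimension is $d+\ell+h-1\geq1$. The integrand is pulled back from a curve, so we need $d=\ell=1$, $h=0$, and the class $pt$. The invariant then counts the fiber through a general point of $B$. This is case (a).

If the class is not $dF$, every map lands in one fixed reducible fiber, with components $F-E_i$ and $E_i$. Boundary classes of positive degree therefore give zero. The class is $d(F-E_i)+jE_i$ with $j\geq0$. The divisor $-(K_{\widetilde Y}+B)$ has degree $0$ on $F-E_i$ and degree $1$ on $E_i$, so the virtual dimension is $j+\ell+h-1$. It is zero only for $j=h=0$ and $\ell=1$. The invariant is then the multiple cover contribution of a $(-1)$-curve meeting $B$ once:
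\[
\int_{[\Mbar_{0}(\PP^1/\infty,(d))]^{\mathrm{vir}}}e\big(H^1(f^*\cO(-1))\big)=\frac{(-1)^{d-1}}{d^2},
\]
by \cite[Theorem 5.1]{BP} or \cite[Proposition 5.2]{GPS}. This is case (b).

Now suppose there is an interior marking. Represent the point classes by points in distinct smooth fibers. This shows that there is only one marking, that the class is $dF$, and that all boundary classes are $1$. We have $d\geq1$ by Lemma~\ref{lem-constant}, and \eqref{eq-vdim} gives the value of $h$. The invariant depends only on a Zariski neighborhood of the fiber through the point. We may therefore assume $\widetilde Y=\PP^1\times\PP^1$, with $B$ a constant section.

Degenerate to the normal cone of a second constant section, keeping the marking on the side of $B$. The new surface carries no interior marking, so by (a) the curve in it consists of $d$ simple fibers with boundary classes $pt$. Each is attached at one point. The rest of the curve is thus connected of genus $h$, with boundary classes $1$, and the gluing factor is $1/d!$.

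The moduli space for the rest of the curve is the product of $C$ with the space $\Mbar$ of one-pointed maps to $\PP^1$ with profiles $(1^d)$ over $0$ and $\mu$ over $\infty$. There is an additional obstruction bundle $\mathbb E^\vee\otimes T_C$. Our invariant is therefore
\[
\frac{(-1)^h}{d!}\int_{[\Mbar]^{\mathrm{vir}}}\lambda_h\,\psi_1^k\,ev_1^*(pt).
\]
Every non-contracted component of a map in $\Mbar$ has a special point over each end of its target component. So stabilizing the domain contracts only rational components with exactly two special points, neither of which is the interior marking. It follows that $\psi_1$, like $\lambda_h$, is pulled back from $\Mbar_{h,1+\ell+d}$. By rigidification~\cite[Section 1.5]{MP}, the class $ev_1^*(pt)\cap[\Mbar]^{\mathrm{vir}}$ pushes forward to the virtual class of rubber maps, and hence to $\DR_h(0,\mu,-1,\ldots,-1)$. This gives (c).
\end{proof}

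For a partition $\mu$, possibly empty, consider the background
\[
\sC_\mu=\big(\PP^1\times\PP^1,\ B,\ |\mu|F,\ ((\mu_j,1))_j,\ 1\big),
\]
with $B$ a constant section. With $x_\mu=\prod_jx_{\mu_j}$, define the linear map
\[
\Phi:\sL\to\QQ[[x_1,x_2,\ldots]],\qquad \Phi(A)=\sum_\mu\fz(\mu)\,\langle A\rangle_{\sC_\mu}\,x_\mu.
\]

\begin{proposition}\label{prop-phi}
The map $\Phi$ is a ring homomorphism. It satisfies $\Phi(p_m)=x_m$ and $\Phi(\tau_k)=\Phi(\btau_k)$.
\end{proposition}

\begin{proof}
Let $A$ be a monomial. All boundary classes in $\sC_\mu$ are $1$, so only components of types (b) and (c) occur. Each of them belongs to exactly one factor of $A$. A factor $\tau_k$ has one component of type (c). A factor $e_m$ has a collection of components of type (b), whose degrees add up to $m$. The value of a component does not depend on the other factors.

So $\langle A\rangle_{\sC_\mu}$ is a sum over the ways of distributing the labeled parts of $\mu$ among the factors of $A$, and each term is a product over the factors. Now
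\[
\Phi(A)=\sum_{\ell\geq0}\frac1{\ell!}\sum_{\mu_1,\ldots,\mu_\ell\geq1}\langle A\rangle_{\sC_\mu}\prod_{j=1}^\ell\mu_jx_{\mu_j}
\]
is an exponential generating function, so it is multiplicative in $A$. The same count gives
\[
1+\sum_{m\geq1}\Phi(e_m)y^m=\exp\Big(\sum_{d\geq1}\frac{(-1)^{d-1}}{d^2}\,d\,x_d\,y^d\Big),\qquad
\Phi(\tau_k)=\sum_{\mu\neq\emptyset}\fz(\mu)\rho_{k,\mu}x_\mu.
\]
Compare the first identity with \eqref{eq-newton} and the second with \eqref{eq-explicit}.
\end{proof}

\subsection{Proof of the correspondence}\label{sec-proof}
Applying Proposition~\ref{prop-vector}(B) to the backgrounds $\sC_\mu$, we obtain a factorization
\[
\Phi=\phi\circ\bv,\qquad \phi=\sum_\mu\fz(\mu)\,x_\mu\,f_{\sC_\mu}:\cF\to\QQ[[x_1,x_2,\ldots]].
\]

\begin{proposition}\label{prop-faithful}
The map $\bv:\QQ[\tau]\to\cF$ is bijective, and $\phi$ is injective.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-phi} and \eqref{eq-triangular}, $\Phi(\tau_k)$ is $x_{k+1}/k!$ plus a polynomial in $x_1,\ldots,x_k$. So $\Phi$ is injective on $\QQ[\tau]$, and hence so is $\bv$. By Proposition~\ref{prop-vector}(A), $\bv$ maps $\QQ[\tau]_{\leq N}$ to $\cF_{\leq N}$. These spaces have the same finite dimension by \eqref{eq-dim}, so $\bv$ is bijective. Finally, $\phi$ is the composition of the inverse of this bijection with the injection $\Phi|_{\QQ[\tau]}$.
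\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
If all brackets of $A$ vanish, then $\Phi(A)=0$ by definition. Conversely, if $\Phi(A)=0$, then $\bv(A)=0$ by Proposition~\ref{prop-faithful}, and all brackets of $A$ vanish by Proposition~\ref{prop-vector}(B).

It remains to find the kernel of $\Phi$. By Proposition~\ref{prop-phi}, it is an ideal containing all $\tau_k-\btau_k$. The quotient of $\sL$ by these differences is $\Lambda$, and $\Phi$ is injective on $\Lambda$ because $\Phi(p_m)=x_m$. So the differences generate the kernel.
\end{proof}

\section{Power sums via the relative theory}\label{sec-relative}

\subsection{Tangency conditions}
We now justify the name given to the $p_m$.

\begin{theorem}\label{thm-tangency}
Let $D\subset S$ be a smooth connected curve which is not contained in any effective curve of class $\beta$. Let $\mu$ be a partition and put $r=D\cdot\beta-|\mu|$. Then
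\[
\langle p_\mu\rangle_\beta=\frac1{r!}\sum_g\big\langle\,1\ \big|\ (\mu_1,pt),\ldots,(\mu_\ell,pt),(1,1)^r\big\rangle^{(S,D),\bullet}_{g,\beta},
\]
where the right-hand side is zero if $r<0$. In particular, the right-hand side does not depend on $D$.
\end{theorem}

The right-hand side is the virtual number of curves which have contact orders $\mu_j$ at fixed points of $D$ and are transverse to $D$ elsewhere. The hypothesis holds whenever $D$ has larger degree than $\beta$ in some projective embedding.

\begin{proof}
Apply \eqref{eq-deg} with $Z=D$, $A'=1$, and $A''=A$ a monomial. By the hypothesis, the curves in the ruled surface $Y$ have degree zero over $D$, so Lemma~\ref{lem-fibers} applies. The components of types (b) and (c) have boundary classes $1$. Let $\kappa$ be the partition formed by their contact orders. Their values do not depend on the ruled surface, so together they contribute $\langle A\rangle_{\sC_\kappa}$.

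The remaining $s=D\cdot\beta-|\kappa|$ contact points lie on components of type (a), which have value $1$. So $\eta$ consists of the parts $(\kappa_j,pt)$ and $s$ parts $(1,1)$, and $\fz(\eta)=\fz(\kappa)/s!$. This gives
\[
\langle A\rangle_\beta=\sum_\kappa\,[x_\kappa]\Phi(A)\cdot\frac1{s!}\sum_g\big\langle\,1\ \big|\ (\kappa_1,pt),(\kappa_2,pt),\ldots,(1,1)^s\big\rangle^{(S,D),\bullet}_{g,\beta}.
\]
Both sides are linear in $A$, and $\Phi(p_\mu)=x_\mu$.
\end{proof}

\begin{example}
For plane cubics, only the first two terms of $p_8=e_1^8-8e_1^6e_2+\cdots$ have nonzero bracket. So $\langle p_8\rangle_3=12-8=4$. This is the number of rational cubics with maximal contact to a general germ, found in \cite{McS}.
\end{example}

\subsection{Hirzebruch surfaces}\label{sec-operators}
Let $B_0$ and $B_\infty$ be the two invariant sections of the Hirzebruch surface $\mathbb F_k$. A local condition defines an operator on $\cF[[t]]$ by
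\[
\sM(A)\,\eta=\sum_{\beta,\eta'}t^{\beta\cdot F}\,\fz(\eta')\,\langle A\rangle_{(\mathbb F_k,\,B_0+B_\infty,\,\beta,\,\eta\cup(\eta')^\vee,\,1)}\cdot\eta',
\]
where $\eta$ is imposed along $B_0$ and $(\eta')^\vee$ along $B_\infty$. Degenerating $\mathbb F_k$ to two copies of itself, as in \cite[Section 4]{CJMR}, shows that $\sM(A'A'')=\sM(A'')\sM(A')$. Up to the normalization of the basis, $\sM(\tau_l)$ is the operator $M_l$ of \cite[Section 6]{CJMR}, with the genus variable set to $1$.

\begin{corollary}
The operators $P_m=\sM(p_m)$ commute, and
\[
M_l=H_l\Big(y^{-1}+\sum_{m\geq1}m\,P_m\,y^m\Big).
\]
The $M_l$ and the blow-up operators $\sM(e_m)$ generate the same algebra.
\end{corollary}

\begin{proof}
The ring $\sL$ is commutative, and $\sM$ vanishes on the ideal of Theorem~\ref{thm-main}.
\end{proof}

\section{Rationality via the resolvent}\label{sec-rational}

Define power series $W_\mu(z)$, independent of any surface, by
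\[
\sum_{k\geq0}(2k+1)!!\,\btau_k\,z^k=\sum_{\mu\neq\emptyset}W_\mu(z)\,p_\mu.
\]

\begin{lemma}\label{lem-W}
Each $W_\mu$ is a rational function whose denominator is a product of factors $1+j^2z/4$ with $1\leq j\leq|\mu|$.
\end{lemma}

\begin{proof}
Consider the resolvent series $\cR=\sum_{n\geq0}(2n-1)!!\,R_nz^n$. By \eqref{eq-lenard}, it satisfies $\cR'=z(2v\cR'+v'\cR-\frac14\cR''')$. Multiplying by $2\cR$ and integrating, we get the quadratic equation of Gelfand and Dickey,
\begin{equation}\label{eq-quadratic}
\cR^2=1+z\big(2v\cR^2-\tfrac12\cR\cR''+\tfrac14(\cR')^2\big).
\end{equation}
With $\sigma=\cR^{1/2}$, it reads $z^{-1}(1-\cR^{-2})=2v-\sigma''/\sigma$. Apply $\partial_z$ and multiply by $-z^2\cR$ to obtain
\[
\cR-(1-2z\partial_z)\cR^{-1}=z^2\big(\sigma\,\partial_z\sigma'-\sigma'\,\partial_z\sigma\big)'.
\]
The right-hand side has no constant term in $y$. For the series $v$ of Definition~\ref{def-completed}, we have $[y^0]\cR=1+\sum_k(2k+3)!!\,\btau_kz^{k+2}$, and therefore
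\begin{equation}\label{eq-inverse}
[y^0]\,\cR^{-1}=1-z^2\sum_\mu W_\mu(z)\,p_\mu.
\end{equation}

Now let the coefficients $v_a$ of $v$ be independent variables. For a monomial $M=v_{a_1}\cdots v_{a_n}$, put $\deg M=\sum a_i$, and write $\cR=\sum_Mc_M(z)\,M\,y^{\deg M}$ with $c_1=1$. For $M\neq1$, the coefficient of $M$ in \eqref{eq-quadratic} expresses
\[
2\Big(1+\frac{(\deg M)^2z}4\Big)c_M
\]
as a polynomial in $z$ and the $c_{M'}$, where $M'$ runs over the proper divisors of $M$. By induction, $c_M$ is rational, and its denominator is a product of factors $1+(\deg M')^2z/4$ with $M'$ dividing $M$. The coefficient of $M$ in $\cR^{-1}$ is a polynomial in these $c_{M'}$, so it has the same property.

By \eqref{eq-inverse}, the series $z^2W_\mu$ is a constant multiple of this coefficient for $M=v_{-1}^{|\mu|}\prod_jv_{\mu_j}$. Every divisor $M'$ of this monomial has $|\deg M'|\leq|\mu|$.
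\end{proof}

\begin{lemma}\label{lem-finite}
For every background there is an integer $N$, depending only on $S$ and $\beta$, such that $\langle p_\mu\rangle_\sB=0$ for $|\mu|>N$. If $H^1(S,\cO_S)=0$ and $\beta$ is effective, one may take $N=\dim|\beta|$.
\end{lemma}

\begin{proof}
It is enough to bound the weight of a monomial $e_{m_1}\cdots e_{m_r}$ with nonzero bracket. Let $\Gamma$ be a general member of a very ample system of such large degree that no effective curve of class $\beta$ contains it. Choose the points $q_i$ to be blown up on $\Gamma\smallsetminus\Delta$.

Since the bracket is nonzero, the class $\widetilde\beta$ contains an effective divisor $\widetilde C$. Its image $C=\pi_*\widetilde C$ has class $\beta$ and satisfies $\pi^*C=\widetilde C+\sum m_iE_i$. So $C$ has multiplicity at least $m_i$ at $q_i$. As $C$ does not contain $\Gamma$, we get $\sum m_i\leq\Gamma\cdot\beta$.

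If $H^1(S,\cO_S)=0$, the class $\beta$ determines a line bundle, whose space of sections $V$ restricts injectively to $\Gamma$. For any linear series on $\Gamma$, vanishing to order $m$ at a general point lowers the dimension by $m$ or leaves no sections, because the Wronskian is nonzero. Choosing the $q_i$ general, one after the other, we get $\sum m_i\leq\dim V-1$.
\end{proof}

\begin{theorem}[Rationality]\label{thm-rational}
Let $\sB$ be a background and let $N$ be the bound constructed in Lemma~\ref{lem-finite}. Then
\[
\sum_{k_1,\ldots,k_n\geq0}\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_\sB\prod_{i=1}^n(2k_i+1)!!\,z_i^{k_i}
=\sum_{|\mu^1|+\cdots+|\mu^n|\leq N}\langle p_{\mu^1}\cdots p_{\mu^n}\rangle_\sB\prod_{i=1}^nW_{\mu^i}(z_i),
\]
where the $\mu^i$ are nonempty partitions. In particular, this series is a rational function whose denominator is a product of factors $1+j^2z_i/4$ with $1\leq j\leq N$. The corresponding series of connected invariants is a rational function of the same form.
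\end{theorem}

\begin{proof}
The identity follows from Theorem~\ref{thm-main} and Lemma~\ref{lem-finite}, and the form of the denominator from Lemma~\ref{lem-W}. The connected series is a polynomial in the disconnected series obtained by splitting $\beta$ into effective classes and distributing the insertions. Both bounds of Lemma~\ref{lem-finite}, namely $\Gamma\cdot\beta$ and $\dim|\beta|$, remain valid for each effective summand of $\beta$.
\end{proof}

For $n=1$, the theorem says that there are polynomials $Q_j$ such that
\[
(2k+1)!!\,\langle\tau_k\rangle_\sB=\sum_{j=1}^NQ_j(k)\Big(-\frac{j^2}4\Big)^k
\]
for all large $k$, that is, in all large genera. The connected statement applies in particular to the vertex multiplicities of the floor diagrams in \cite{CJMR}, with fixed size and fixed adjacent flags.

\begin{example}
The recursion in Lemma~\ref{lem-W} gives
\[
W_{(1)}=\frac1{1+z/4},\qquad
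W_{(2)}=\frac{3z}{(1+z/4)(1+z)},\qquad
W_{(1,1)}=\frac{z^2(60+35z+2z^2)}{16(1+z/4)^3(1+z)}.
\]
For lines in $\PP^2$ we have $N=2$, $\langle p_1\rangle_1=0$ and $\langle p_2\rangle_1=\langle p_1^2\rangle_1=1$. The one-point series is
\[
W_{(2)}+W_{(1,1)}=\frac{z(24+18z+z^2)}{8(1+z/4)^3},\qquad\text{so}\qquad
\langle\tau_{g+1}(pt)\rangle_{g,1}=\frac{1-g}{(-4)^g\,(2g+1)!!}.
\]
The values $1,\,0,\,-\frac1{240},\,\frac1{3360}$ for $g\leq3$ agree with a direct calculation by torus localization. The pole at $z=-1$ cancels, so not every pole allowed by Theorem~\ref{thm-rational} occurs.
\end{example}

\section{Hodge classes}\label{sec-hodge}

Let $\langle A\rangle^u_\sB\in\QQ[[u]]$ be the bracket of Definition~\ref{def-bracket} with the additional insertion
\[
c(u)=\sum_{j\geq0}(-u^2)^j\lambda_j.
\]
Let $H_k^u(v)$ be the right-hand side of \eqref{eq-buryak} with $c(u)$ inserted in each integral. These are the Hamiltonians of the double ramification hierarchy of the Hodge classes. Buryak~\cite{Bur,Bur2} identifies it, up to rescaling, with the intermediate long wave hierarchy.

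\begin{theorem}\label{thm-hodge}
Put
\[
\btau_k^{\,u}=H_k^u\Big(y^{-1}+\sum_{m\geq1}\frac{2\sin(mu/2)}{u}\,p_m\,y^m\Big)\in\Lambda[[u]].
\]
Then $\langle\tau_{k_1}\cdots\tau_{k_n}A\rangle^u_\sB=\langle\btau^{\,u}_{k_1}\cdots\btau^{\,u}_{k_n}A\rangle^u_\sB$ for every background $\sB$ and every $A\in\sL$.
\end{theorem}

\begin{proof}
The class $c(u)$ is multiplicative under disjoint union and gluing, so \eqref{eq-deg} still holds. Lemma~\ref{lem-constant} is unchanged. Define $\bv^u$, $\phi^u$ and $\Phi^u=\phi^u\circ\bv^u$ as before. The proof of Proposition~\ref{prop-vector} shows that the coefficient of $u^{2j}$ in $\bv^u(A)$ has weight at most $\wt A+j$. So $\bv^u(A)\in\cF[[u]]$, and this vector determines all brackets of $A$. The map $\phi^u$ is injective on $\cF[[u]]$ because its reduction $\phi$ modulo $u$ is injective. It is therefore enough to show that $\Phi^u$ is a ring homomorphism with $\Phi^u(\tau_k)=\Phi^u(\btau_k^{\,u})$.

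We revisit Lemma~\ref{lem-fibers}, using that $c(u)$ has degree at most $h$ in genus $h$. For an unmarked component of class $dF$, the virtual dimension is $d+\ell+h-1\geq h+1$. So $d=\ell=1$, and the integrand is a multiple of $\lambda_h\cdot pt$. Over a general point of $C$, the virtual class is divisible by $\lambda_h$. Hence $h=0$, and case (a) is unchanged.

For the other unmarked components, of class $d(F-E_i)+jE_i$, the virtual dimension $j+\ell+h-1$ must be at most $h$. So again $j=0$ and $\ell=1$. By \cite[Theorem 5.1]{BP}, the value in case (b), summed over the genus, is now
\[
\sum_{h\geq0}(-u^2)^h\int_{[\Mbar_{h}(\PP^1/\infty,(d))]^{\mathrm{vir}}}\lambda_h\,e\big(H^1(f^*\cO(-1))\big)
=\frac{(-1)^{d-1}}{d^2}\cdot\frac{du/2}{\sin(du/2)}.
\]
The evaluation in case (c) used only case (a) and rigidification. It gives the same integral with $c(u)$ inserted, summed over the genus.

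As in Proposition~\ref{prop-phi}, it follows that $\Phi^u$ is a ring homomorphism with
\[
\Phi^u(p_m)=\frac{mu/2}{\sin(mu/2)}\,x_m,\qquad
\Phi^u(\tau_k)=H_k^u\Big(y^{-1}+\sum_{m\geq1}m\,x_m\,y^m\Big).
\]
The first formula shows that the second expression equals $\Phi^u(\btau_k^{\,u})$.
\end{proof}

\end{document}
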